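\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\bS}{\mathbb S}
\newcommand{\bT}{\mathbf T}
\newcommand{\bq}{\mathbf q}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fU}{\mathfrak U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\tr}{\mathrm{tr}}
\newtheorem{thm}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newenvironment{pf}{\noindent{\bf Proof:}}{\hfill$\square$\medskip}

\title{Integral cohomology of Siegel varieties\\ under residual irreducibility}
\author{Claude}
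\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

{\bf 1.1.} Let $G=GSp(2g)$ over $\Q$, with $g\geq1$. To run the Taylor--Wiles method or Hida theory on the Betti cohomology of Siegel varieties, one wants its localization at a maximal ideal $\m$ of the Hecke algebra to sit in the middle degree $d=g(g+1)/2$ and to have no $p$-torsion. Mokrane and Tilouine \cite[Th.~1]{MT} proved this for the ideal attached to a cuspidal representation of weight $\lambda$. They assume that $p>5$ is prime to the level, that $p-1>|\lambda+\rho|$, and that the spin Galois representation is ordinary and has large residual image. The last condition is a strong form of residual irreducibility. We show that residual irreducibility suffices by itself, for every prime $p$, every level and every weight.

Since \cite{MT}, Lan and Suh \cite{LSu} have obtained vanishing without localization for small and sufficiently regular weights. Caraiani and Scholze \cite{CS}, working with unitary groups, introduced a condition at an auxiliary prime: $\m$ is {\it generic} at $q\neq p$ if no root takes the value $q$ on the Satake parameter at $q$ modulo $\m$. After work of Hamann and Lee \cite{HL} which includes $g=2$, the best result for Siegel varieties is that of Yang and Zhu \cite{YZ}. If $p>2g$ and $\m$ is generic at an odd prime not dividing the level, then the localized $H^i$ vanishes for $i<d$ and the localized $H^i_c$ vanishes for $i>d$. This leaves out the primes $p\leq2g$. It also leaves out the irreducible representations which are nowhere generic, and these occur even for $p>2g$ (Section 5.4). Under irreducibility alone, the closest result we know is Koshikawa's \cite{K} for Harris--Taylor varieties of dimension $n-1$. It gives concentration in the middle degree for $n\leq3$ and, with some exceptions, for $n=5$.

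\bigskip\noindent
{\bf 1.2.} For a neat open subgroup $U\subset G(\hat\Z)$, let $S_U$ be the complex Siegel variety of level $U$. Let $p$ be any prime, and let $\cO$ be the ring of integers of a finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $k$. Fix a multiple $N$ of $p$ such that $U\supset U(N)$. A {\it coefficient module} is a finitely generated $\cO$-module $L$ with a continuous action of $U$ through its components at the primes dividing $N$. Any stable lattice $V_\lambda(\cO)$ in an algebraic representation is an example.

For $\ell\nmid N$, let $P^{st}_\ell(X)$ be the characteristic polynomial of the Satake parameter in the standard representation of $SO_{2g+1}$. Its coefficients lie in the spherical Hecke algebra of $G'=Sp(2g)$, which is a subalgebra of that of $G$. Let $\bT$ be the $\cO$-algebra generated by all these coefficients, and $\m$ a maximal ideal of $\bT$ with residue field $k$.

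\bigskip\noindent
{\bf 1.3.} Write $\Gamma$ for the absolute Galois group of $\Q$. We always suppose:

\medskip
{\bf (Gal)} There is a continuous semisimple $\bar\rho:\Gamma\to GL_{2g+1}(\bar k)$, unramified outside $N$, whose Frobenius characteristic polynomials are the $P^{st}_\ell$ modulo $\m$.

\medskip\noindent
This is no restriction: by Scholze's work \cite{S1} it holds whenever $\m$ occurs in the cohomology (see Section 3). We consider two further conditions.

\medskip
{\bf (NE)} $\bar\rho$ contains no subrepresentation $\sigma\oplus\sigma^\vee$ with $\sigma\neq0$.

\medskip
{\bf (Irr)} $\bar\rho$ is the semisimplification of a homomorphism $\Gamma\to SO_{2g+1}(\bar k)$ whose projective spin representation, of dimension $2^g$, is irreducible.

\medskip\noindent
Condition (NE) is the weakest natural meaning of ``non-Eisenstein''. It follows from (Irr), since a spin-irreducible subgroup lies in no proper parabolic (see Section 3.3).

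\bigskip\noindent
{\bf 1.4.} We prove the following.

\begin{thm}
Assume {\bf (Irr)}. For every coefficient module $L$:

(i) $H^\bullet_c(S_U,L)_\m=H^\bullet(S_U,L)_\m=H^d(S_U,L)_\m$.

(ii) If $L$ is $\cO$-free, then $H^d(S_U,L)_\m$ is $\cO$-free of finite rank, and $H^\bullet(S_U,L\otimes\Q_p/\Z_p)_\m$ is cofree and concentrated in degree $d$.
\end{thm}

\noindent{\bf Comments:}

1) Suppose that the residual representation of \cite{MT} takes its values in $GSpin_{2g+1}$, compatibly with the Satake parameters, as is expected. Then their large image hypothesis (RLI) implies (Irr). Their localization is a direct summand of ours, and none of their other hypotheses is needed. We do not assume that $\m$ comes from a class of characteristic zero.

2) We use the Galois representations of \cite{S1}, and hence Arthur's classification \cite{A}. That classification relies on \cite{AG} and on the twisted weighted fundamental lemma, for which see the recent preprint \cite{HD}.

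\medskip
One would like to replace (Irr) by (NE). We can do so for $p=2$, and in two further cases.

\begin{thm}
The conclusions of Theorem 1 hold under {\bf (NE)} together with any one of the following conditions:

(a) $p=2$;

(b) $p\nmid 2g+1$ and $\bar\rho$ is irreducible on $\mathrm{Gal}(\overline\Q/\Q(\mu_p))$;

(c) some element of $\bar\rho(\mathrm{Gal}(\overline\Q/\Q(\mu_p)))$ has the eigenvalues of a regular semisimple element of $SO_{2g+1}$.
\end{thm}

For odd $p$ we neither prove nor disprove the statement under (NE) alone. Section 5.4 gives a case where the method stops.

\bigskip\noindent
{\bf 1.5.} The proof does not use comparison theorems at $p$. Suppose that there is cohomology above degree $d$. We deform it until its Galois representation is large, by means of three tools.
\begin{itemize}
\item Adding Taylor--Wiles primes increases the number of diamond operators, but not the number of relations of the top cohomology group. Its support therefore has bounded codimension. At a generic point of the support, the inertia at one of the new primes generates a torus (Proposition 4).
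\item If this torus is not maximal, irreducibility provides a Galois element that is closer to being regular (Lemma 3). We choose new primes with this Frobenius and repeat.
\item Once the torus is maximal, the nearby cycles at the last prime are supported on the ordinary locus. Artin's vanishing theorem then gives a contradiction (Proposition 3).
\end{itemize}

Several ideas are borrowed. Taylor--Wiles primes of parahoric level are due to Thorne \cite{T}, and to Whitmore \cite{W} for general groups. Patching of complexes is due to Calegari and Geraghty \cite{CG}, patching by ultraproducts to Scholze \cite{S2}, and patching at a non-maximal prime to Skinner and Wiles \cite{SW} (see also \cite{P}). Nearby cycles at level $\Gamma_1(q)$ were studied through Oort--Tate theory by Haines and Rapoport \cite{HR}, and the Siegel case was considered by Haines and Stroh. Affineness in the minimal compactification is used as in \cite{CS}. An annihilation statement in the spirit of Proposition 3, for unitary groups and an unramified Hecke operator, is proved in \cite{AHTW}.

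\section{Cohomology of Siegel varieties and Hecke operators}

\subsection{Cochains, and a reduction}

Choose a set $\Sigma$ of primes not dividing $N$, of density zero, which contains infinitely many primes of every Chebotarev class. This is possible because there are only countably many classes. From now on the subscript $\m$ means localization with respect to the operators at the primes of $\Sigma$ only. The localization of Section 1 is a direct summand of this one.

Let $\mathcal C$ be the complex of singular cochains, with coefficients in $k$, of $G(\Q)\backslash(\mathfrak H^\pm_g\times G(\A_f))$, where $G(\A_f)$ is given the discrete topology. For neat $K$, the invariants $\mathcal C^K$ are the cochains of $S_K$, and double cosets act on them. If $K$ is hyperspecial at $\Sigma$, put
$$C(K)=(\tau_{\leq2d}\,\mathcal C^K)_\m .$$
Let $K'$ be normal in $K$ and also hyperspecial at $\Sigma$. Then $\mathcal C^{K'}$ is a complex of free $k[K/K']$-modules, homotopy equivalent to such a complex in degrees $[0,2d]$. Hence $C(K')$ consists of projective $k[K/K']$-modules, and the trace identifies its coinvariants with $C(K)$.

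It suffices to prove the following for $U=U(N)$, when $N$ has a divisor $\geq3$ prime to $p$:
$$(*)\qquad H^\bullet_c(S_U,k)_\m=H^\bullet(S_U,k)_\m,\quad\text{and this vanishes in degrees }>d.$$
Indeed, the operators of $\bT$ are self-adjoint because $-1$ lies in the Weyl group. So $(*)$ and Poincar\'e duality give concentration in degree $d$. Now let $U$ be arbitrary and $\varpi L=0$. Enlarge $N$ so that $U(N)$ acts trivially on $L$. The algebra $k[U/U(N)]$ is self-injective, so $C(U(N))$ is homotopy equivalent to a projective module placed in degree $d$. Tensoring with $L$ and taking invariants shows that $H^\bullet(S_U,L)_\m$ lies in degree $d$. The localized boundary cohomology of $L$ vanishes by Hochschild--Serre. D\'evissage and passage to the limit give (i) for all $L$. Assertion (ii) follows from the long exact sequences for multiplication by $\varpi$.

Until the end of Section 5 we take $U=U(N)$ as in $(*)$, and we assume (NE).

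\subsection{Auxiliary primes}

Let $T$ be the diagonal torus of $G$ and $T'=T\cap G'$. An {\it auxiliary prime of level $n\geq1$} is a prime $q\equiv1\bmod p^n$, with $q\nmid N$ and $q\notin\Sigma$. It comes with a generator of $\F_q^\times$ and a standard parabolic $P$, whose Levi subgroup we write as
$$M=GL(m_1)\times\dots\times GL(m_z)\times GSp(2h).$$
Let $K_P\subset G(\Z_q)$ be the corresponding parahoric. The determinants of the $z$ linear blocks define a surjection
$$\psi:K_P\to(\F_q^\times)^z\to\Delta_q=(\Z/p^n)^z .$$
Let $K^1_P$ be its kernel, and let $y_1,\dots,y_z$ be the standard generators of $\Delta_q$. For a finite set $Q$ of auxiliary primes, define $U_0(Q)\supset U_1(Q)$ by replacing $G(\Z_q)$ by $K_P$, resp.\ $K_P^1$, at each $q\in Q$. Their quotient is $\Delta_Q=\prod\Delta_q$.

For $\xi\in X_*(T)$, identified with $\xi(q)\in T(\Q_q)$, let $U_{q,\xi}=[K_P^1\xi K_P^1]$. It commutes with $\Delta_q$, because $\Delta_q$ is represented in $T'(\Z_q)$. The restriction of $\psi$ to $M(\Z_q)$ extends to a character of $M(\Q_q)$. By the Iwahori decomposition, it follows that $\psi(\gamma)=\psi(\xi^{-1}\gamma\xi)$ on $K_P\cap\xi K_P\xi^{-1}$. Hence $K^1_P\xi K^1_P/K^1_P\to K_P\xi K_P/K_P$ is bijective. So $U_{q,\xi}$ induces $[K_P\xi K_P]$ on the $\Delta_q$-coinvariants of $C(U_1(Q))$.

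\subsection{Parahoric Hecke algebras modulo $p$}

In this subsection $K$, $K_P$, $\Xi$, $W$, $W_M$ denote the products over $q\in Q$ of $G(\Z_q)$, of $K_P$, of $X_*(T)$ and of the Weyl groups of $G$ and $M$. Put $R=k[\Xi]^W$ and $R_M=k[\Xi]^{W_M}$. Let $\mathcal H$ be the $k$-linear category with objects $K$ and $K_P$ whose morphisms are the combinations of double coset operators. Among these are the inclusion $\iota$ of $K$-invariants into $K_P$-invariants, and the trace $\tr$ in the other direction.

Since $q=1$ in $k$, the Hecke algebra of the Iwahori subgroup $I$ is the group algebra $k[\Xi\rtimes W]$. A morphism of $\mathcal H$ is determined by its effect on the representation compactly induced from the trivial character of $I$. There the $K_P$-invariants form the right ideal generated by $\sum_{w\in W_M}w$, and similarly for $K$. Evaluating on these generators, we find:
\begin{itemize}
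\item $[K\xi K]$ and $[K_P\xi K_P]$ are the left multiplications by the sums of the orbits $W\xi$ and $W_M\xi$;
\item $\iota$ is the inclusion, and $\tr$ is left multiplication by $\sum_{w\in W/W_M}w$.
\end{itemize}
Thus $R$ acts at level $K$ and $R_M$ acts at level $K_P$. The maps $\iota$ and $\tr$ are $R$-linear, and $\tr\circ a\circ\iota=\sum_{w\in W/W_M}w(a)$ for $a\in R_M$. By Macdonald's formula at $q=1$, the action of $R$ is the one given by the Satake isomorphism.

\begin{lem}
Let $E\supset k$ be an algebraically closed field. Consider a $k$-linear functor from $\mathcal H$ to graded $E$-vector spaces, with values $H$ at $K$ and $H'$ at $K_P$, and assume $\dim H<\infty$. Let $t\in\mathrm{Hom}(\Xi,E^\times)$ have stabilizer $W_t\subset W_M$. Then there is $e\in R_M\otimes E$ such that $H'[1/e]$ is isomorphic, as a graded space, to the generalized eigenspace $H_t$ of $R$.
\end{lem}

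\begin{pf}
Extend scalars to $E$. For $w\notin W_M$, the point $w^{-1}t$ is not in $W_Mt$. So there is $b\in R_M$ with $(wb)(t)\neq b(t)$ for all $w\notin W_M$. Put
$$f(X)=\prod_{w\in W/W_M,\ w\neq1}(X-wb)=\sum_ja_jX^j\in R_M[X],\qquad e_0=f(b).$$
Then $e_0(t)\neq0$, and $f(wb)=0$ for $w\notin W_M$. Define $\alpha:H\otimes_RR_M\to H'$ and a map $\beta$ in the other direction by
$$\alpha(v\otimes a)=a\,\iota(v),\qquad\beta(v')=\sum_j\tr(b^jv')\otimes a_j .$$
The formulas above give $\alpha\beta=e_0$ and $\beta\alpha=e_0$.

Choose a multiple $e$ of $e_0$ which is non-zero at $t$ and vanishes at the other points of the finite support of $H\otimes_RR_M$. Then $H'[1/e]$ is the localization of $H\otimes_RR_M$ at $t$. The completions of $R$ and $R_M$ at $t$ agree, both being the $W_t$-invariants in the completion of $E[\Xi]$. So this localization is $H_t$.
\end{pf}

\section{Galois representations}

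\subsection{Determinants}

We use determinants in the sense of Chenevier \cite{Ch}. Over an algebraically closed field, a determinant of an abstract group comes from a unique semisimple representation. Let $\bT_Q$ be the $\cO[\Delta_Q]$-algebra generated by the coefficients of the $P^{st}_\ell$, for $\ell\nmid N$ and $\ell\notin Q$. For $q\in Q$, let $\tau_q$ be an inertia element at $q$ corresponding to the chosen generator of $\F_q^\times$.

\begin{pro}
There is an ideal $J\subset\bT_Q$, with $\bT_Q/J$ finite over $\cO$, such that $J^{2d+1}$ kills $H^\bullet_c(S_{U_1(Q)},k)$. It can be chosen so that there is a continuous determinant of $\Gamma$ of dimension $2g+1$, with values in $\bT_Q/J$, satisfying:

(i) it is unramified outside $N$ and $Q$, with Frobenius characteristic polynomials $P^{st}_\ell$;

(ii) for $q\in Q$, the characteristic polynomial of $\tau_q$ is
$$(X-1)^{2h+1}\prod_{j=1}^z(X-y_j)^{m_j}(X-y_j^{-1})^{m_j}.$$
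\end{pro}

\begin{pf}
Each component of $S_{U_1(Q)}$ is the locally symmetric space of $G'$ of level $U_1(Q)\cap G'(\A_f)$, compatibly with $\bT_Q$. We apply \cite[Th.~4.3.1]{S1}, which concerns the whole prime-to-$p$ Hecke algebra. It gives a finite sum of spaces of holomorphic cusp forms, of scalar weights $>g$ and of the same prime-to-$p$ level, whose annihilator kills the completed cohomology with compact supports modulo $p$. Let $J$ be this annihilator in $\bT_Q$. By Hochschild--Serre, $J^{2d+1}$ kills $H^\bullet_c$ at finite level.

The generators of $\bT_Q$ are commuting normal operators for the Petersson product. So $\bT_Q/J$ embeds into a finite product $\prod_f\overline\Q_p$ indexed by eigenforms. Each $f$ has a Galois representation $\rho_f$ satisfying (i) \cite[Cor.~5.1.7]{S1}. By the Chebotarev theorem and \cite[Ex.~2.32]{Ch}, the product of their determinants takes its values in $\bT_Q/J$.

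It remains to check (ii) for each $\rho_f$. Let $\pi$ be an irreducible summand of the representation of $G'(\A)$ generated by $f$. Then $\pi_q$ has a vector on which the Iwahori subgroup acts through the character of $T'(\F_q)$ given by $\psi$ and the eigenvalues of the $y_j$. So $\pi_q$ is a subquotient of a principal series induced from an extension $(\chi_1,\dots,\chi_g)$ of this character to $T'(\Q_q)$.

The extended cuspidal support of a member of a local Arthur packet is the one prescribed by its parameter \cite[\S4.1]{Mo}. Hence the transfer of $\pi$ to $GL_{2g+1}$ has cuspidal support $\{1,\chi_i^{\pm1}\}$ at $q$. By local-global compatibility up to semisimplification for its self-dual cuspidal constituents \cite{CH}, the semisimplification of $\rho_f$ at $q$ is $1\oplus\bigoplus(\chi_i\oplus\chi_i^{-1})$. This gives (ii).
\end{pf}

By (i) and density, every $\sigma\in\Gamma$ has determinant $1$ and the same characteristic polynomial as $\sigma^{-1}$.

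\subsection{The boundary}

\begin{pro}
The map $H^\bullet_c(S_{U_1(Q)},k)_\m\to H^\bullet(S_{U_1(Q)},k)_\m$ is bijective.
\end{pro}

\begin{pf}
This is the usual argument; compare \cite[Th.~2.4.2]{ACC}. A system of eigenvalues in the cohomology of the Borel--Serre boundary occurs in the stratum of some proper parabolic of $G'$. Apply Hochschild--Serre to the unipotent radical, and then to a deeper level at $p$. The system is then obtained, by the Satake transform, from one occurring in the cohomology with constant coefficients $\bar k$ of a locally symmetric space of the Levi subgroup $\prod GL(n_i)\times Sp(2g')$.

The linear factors have Galois representations by \cite[Cor.~5.4.3]{S1}. The symplectic factor has one, say $\rho_0$, by Proposition 1 in genus $g'$, Poincar\'e duality and Hochschild--Serre. So our system is attached to $\rho_0\oplus\bigoplus(\sigma_i\oplus\sigma_i^\vee)$, where the $\sigma_i$ are cyclotomic twists of the representations attached to the linear factors. If the system agreed with $\m$ on $\Sigma$, this sum would be $\bar\rho$, contrary to (NE).
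\end{pf}

Put $A_Q=(\bT_Q/(J,\varpi))_\m$. The Frobenius elements at $\Sigma$ are dense, and $\Delta_Q$ is a $p$-group. So $A_Q$ is either zero or a finite local ring with residue field $k$, whose determinant lifts $\bar\rho$. Propositions 1 and 2 give
\begin{equation}\label{ann}
a^{2d+1}\cdot H^\bullet(C(U_1(Q)))=0\qquad\text{for all }a\in\ker(\bT_Q\to A_Q).
\end{equation}

\subsection{Representations that specialize to $\bar\rho$}

Let $E\supset k$ be algebraically closed, and let $V$ be the split quadratic space of dimension $2g+1$ over $E$. Let $\bS$ be its spin module. Put $\overline V=V$ if $p$ is odd. If $p=2$, let $\overline V$ be the quotient of $V$ by the radical of its bilinear form; then $SO(V)\to Sp(\overline V)$ is bijective on points. A subgroup of $SO(V)$ lies in no proper parabolic if and only if $\overline V$ is a direct sum of pairwise non-isomorphic, irreducible, non-degenerate subspaces.

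\begin{lem}
Assume (Irr), or condition (a) or (b) of Theorem 2. Let $\Gamma^*$ be a group with a surjection onto $\bar\rho(\Gamma)$. Let $\rho:\Gamma^*\to GL_{2g+1}(E)$ be semisimple and self-dual, with trivial determinant. Suppose that its characteristic polynomials have coefficients in a local subring of $E$ with residue field $k$, and reduce to those of $\bar\rho$. Then:

(i) $\rho$ is irreducible on every subgroup on which $\bar\rho$ is irreducible;

(ii) $\rho$ is the semisimplification of a homomorphism $\Gamma^*\to SO(V)$ whose image lies in no proper parabolic;

(iii) if $p$ is odd and (Irr) holds, this image is irreducible on $\bS$.
\end{lem}

\begin{pf}
Choose a valuation ring of $E$ dominating the local subring. The characteristic polynomials of any constituent of $\rho$, or of a restriction of $\rho$, have their coefficients in it. So each constituent has a semisimple reduction, and these reductions add up to $\bar\rho$. This proves (i). It also shows that $\rho$ satisfies (NE), so that its constituents are distinct and self-dual.

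If $p=2$, a non-trivial self-dual irreducible representation is symplectic (Fong's lemma). Hence $\rho=1\oplus\overline V$, and (ii) follows. In case (b) with $p$ odd, $\rho$ is irreducible and self-dual of odd dimension, hence orthogonal.

Now let $p$ be odd and assume (Irr). Choose $\gamma_1,\dots,\gamma_r\in\Gamma^*$ which generate $\bar\rho(\Gamma)$ and whose images span the algebra generated by $\rho(\Gamma^*)$. We use two facts. The invariant functions on $GL_n^r$ are generated by the coefficients of the characteristic polynomials of words \cite{Do}. For a reductive subgroup $H\subset GL_n$, the map $H^r/\!/H\to GL_n^r/\!/GL_n$ is finite \cite[Th.~1.1]{Ma}. Consequently, if a tuple lies in a closed conjugation-stable subset of $H^r$ defined over $\F_p$, then its reduction is the semisimplification of a tuple in the same subset.

Take first $H$ symplectic. A symplectic constituent of $\rho$ would have a symplectic reduction. This is impossible, because $\bar\rho$ is a multiplicity-free sum of orthogonal irreducibles. This proves (ii). Next take $H=SO_{2g+1}$ and the set of tuples which are reducible on the spin module. Any tuple in $H$ with semisimplification $(\bar\rho(\gamma_i))$ has no stable isotropic subspace. It is therefore $H$-conjugate to the tuple given by (Irr), and so is not in that set. This proves (iii).
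\end{pf}

\section{Nearby cycles at an auxiliary prime}

Let $q\in Q$ be an auxiliary prime whose parabolic is the Borel subgroup, so that $z=g$. Put
$$\delta_q=\prod_{c\in\{-2,\dots,2\}^g,\ c\neq0}(y_1^{c_1}\cdots y_g^{c_g}-1)\in k[\Delta_q].$$
This element is unchanged if the $y_j$ are permuted or inverted.

\begin{pro}
For $i>d$, the element $\delta_q^{2d+2}$ kills the image of $H^i_c(S_{U_1(Q)},k)$ in $H^i(S_{U_1(Q)},k)$. Hence it kills $H^i(C(U_1(Q)))$.
\end{pro}

\begin{pf}
The second assertion follows from the first and Proposition 2.

Let $\cX$ over $\Z_q$ be the Iwahori model of $S_{U_0(Q)}$. It classifies chains $A_0\to\dots\to A_g$ of isogenies of degree $q$, with compatible principal polarizations on $A_0$ and $A_g$ and a level structure away from $q$. It is proper over the smooth model $\mathcal A$ of $S_U$. Let $\cL$ be the direct image of $k$ under the $\Delta_Q$-covering of its generic fibre. Let $\cF=R\Psi\cL$, on the geometric special fibre $\cX_s$. Write $\cX^{ord}\subset\cX_s$ for the ordinary locus and $\mathcal Z$ for its complement.

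\medskip
1) {\it $\delta_q$ kills the stalks of the $R^j\Psi\cL$ on $\mathcal Z$.}

The coverings attached to the other primes of $Q$ are \'etale over $\cX$, so we may ignore them. Let $H_i=\ker(A_{i-1}\to A_i)$. The $\Delta_q$-covering is a quotient of the scheme of generators of $H_1,\dots,H_g$. Over a strict henselization of $\cX$, the generators of $H_i$ are the $(q-1)$-th roots of its Oort--Tate parameter $a_i$ \cite{OT}. The cotangent module of $H_i$ is cyclic with annihilator $(a_i)$. So $a_i$ is a unit times $d_i=\det(\omega_{A_i}\to\omega_{A_{i-1}})$. Thus $\cL$ is locally the Kummer sheaf of $(d_1,\dots,d_g)$, free of rank one over $k[\Delta_q]$.

We recall the local model \cite{dJ,NG}. It classifies direct summands $F_0,\dots,F_g$ of rank $g$ in the free module of rank $2g$, with $F_0$ and $F_g$ Lagrangian and $\varphi_i(F_i)\subset F_{i-1}$. Here $\varphi_i$ multiplies the $i$-th coordinate by $q$. The torus $T'$ acts on it, through $2g$ distinct characters $\eta_j$ on the coordinates. The special fibre is a union of Iwahori orbits, each containing a $T'$-fixed point. The strict henselization of $\cX$ at a closed point of $\cX_s$ is isomorphic to that of the local model at such a fixed point $w$, and the $\omega_{A_i}$ correspond to the $F_i$.

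At $w$, each $F_i$ is a coordinate subspace, with index set $I_i$, and $I_i\setminus\{i\}\subset I_{i-1}$. Let $\mathcal U$ be the $T'$-stable neighbourhood of $w$ on which each $F_i$ is a graph over that subspace. On $\mathcal U$ the $d_i$ are functions, and they satisfy
$$d_i(tv)=\kappa_i(t)\,d_i(v),\qquad\kappa_i=\sum_{j\in I_{i-1}}\eta_j-\sum_{j\in I_i}\eta_j .$$
Either $I_i=I_{i-1}$, or $\kappa_i=\eta_j-\eta_i\neq0$ for some $j\neq i$. In the first case $\varphi_i$ is bijective at $w$ on $F_i$ or on the quotient by $F_i$, so $H_i$ is \'etale or multiplicative. If this happens for all $i$, the point is ordinary. So at a point of $\mathcal Z$ there is a coordinate cocharacter $\nu$ of $T'$ for which $c=(\langle\kappa_i,\nu\rangle)_i$ is a non-zero element of $\{-2,\dots,2\}^g$.

Let $\mathrm{act}$ and $\mathrm{pr}$ be the maps $\mathbb G_m\times\mathcal U\to\mathcal U$ given by the action through $\nu$ and by the projection. Both are smooth. We have $\mathrm{act}^*\cL\cong\mathcal K\otimes_{k[\Delta_q]}\mathrm{pr}^*\cL$, where $\mathcal K$ is a Kummer sheaf, lisse on $\mathbb G_m$ over $\Z_q$, with monodromy $y^c$. By smooth base change, the same relation holds for $R^j\Psi\cL$. Restrict it to $\mathbb G_m\times\{w\}$. The left side becomes constant, so $y^c$ acts trivially on the stalk at $w$. This proves 1).

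\medskip
2) We have $\dim\mathrm{supp}\,R^j\Psi\cL\leq d-j$, and $R\Psi$ commutes with duality \cite[\S4]{I}. By 1), $\delta_q^{d+1}$ kills $H^\bullet_c(\mathcal Z,\cF)$. The dual of $\cL$ is $\cL$ with the inverse action of $\Delta_Q$. So $\delta_q^{d+1}$ also kills $H^\bullet_{\mathcal Z}(\cX_s,\cF)$. In the sequence
$$H^i_c(\cX^{ord},\cF)\to H^i_c(\cX_s,\cF)\to H^i(\cX_s,\cF)\to H^i(\cX^{ord},\cF),$$
it therefore kills the cokernel of the first map and the kernel of the last.

Let $\mathcal Y$ be the locus where the Hasse invariant is non-zero in the minimal compactification of $\mathcal A_s$. It is affine, because the Hodge line bundle is ample there \cite[Ch.~V]{FC}. The map $f:\cX^{ord}\to\mathcal Y$ is quasi-finite, so $f_!\cF$ satisfies the same support condition as $\cF$. By Artin's theorem, $H^i(\mathcal Y,f_!\cF)=0$ for $i>d$. The composite of the three maps above factors through this group. Hence $\delta_q^{2d+2}$ kills the middle map for $i>d$.

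\medskip
3) Consider the normalization of $\mathcal A$ in the Siegel variety of level $U_1(Q)$. By Lan and Stroh \cite[I, Cor.~5.20 and II, Cor.~4.6]{LS}, the cohomology of its nearby cycles is that of its geometric generic fibre, with or without compact supports. Nearby cycles commute with proper direct images. So the middle map in 2) is $H^i_c(S_{U_1(Q)},k)\to H^i(S_{U_1(Q)},k)$.
\end{pf}

\section{Proof of Theorems 1 and 2}

\subsection{A lemma on subgroups of $SO_{2g+1}$}

For $s\in SO(V)$, define $z(s)$ to be $g$ minus the rank of the system of roots which are trivial on the semisimple part of $s$. Concretely, $z(s)$ is the number of pairs $\{\beta,\beta^{-1}\}$ of eigenvalues $\beta\neq\pm1$, plus one if $p$ is odd and the eigenvalue $-1$ has multiplicity exactly $2$. The function $z$ is lower semicontinuous, and $z(s)=g$ if and only if $s$ is regular semisimple.

\begin{lem}
Let $\cG\subset SO(V)$ be a closed subgroup lying in no proper parabolic, and let $\cG'$ be a closed normal subgroup. Suppose that $\cG/\cG'$ is commutative, and that its finite quotients are cyclic if $p$ is odd and are $2$-groups if $p=2$. Assume one of the following:

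$(\alpha)$ $p$ is odd and $\cG$ is irreducible on $\bS$;

$(\beta)$ $p=2$;

$(\gamma)$ $p\nmid2(2g+1)$ and $\cG'$ is irreducible on $V$.

\noindent Suppose that $\cG'$ contains the connected centre $Z$ of a Levi subgroup of $SO(V)$, with $z=\dim Z<g$. (The case $Z=1$ is allowed.) Then $z(s)>z$ for some $s\in\cG'$.
\end{lem}

\begin{pf}
Suppose that $z(s)\leq z$ on $\cG'$. In case $(\gamma)$ we replace $\cG$ by $\cG'$. When a group acts on $\bS$, we mean its preimage in $Spin(V)$. We shall use several times that a finite $p$-group acts by scalars in any semisimple projective representation over $E$.

\medskip
1) {\it The torus $Z$.} The group $\cG^0$ is reductive, because $\overline V$ is semisimple. So $(\cG/\cG')^0$ is a quotient of the connected centre of $\cG^0$, on which $\cG$ acts through a finite group. If this quotient were non-trivial, $\cG$ would centralize a non-trivial torus and lie in a proper parabolic. Hence $\cG^0\subset\cG'$. A general element $s$ of a torus has $z(s)$ at least the dimension of that torus. Therefore $Z$ is a maximal torus of $\cG^0$.

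Let $\cN$ be the normalizer of $Z$ in $\cG$. Then $\cG=\cG^0\cN$, and $\cN/Z$ is finite. The weights of $Z$ on $V$ are $0$ and $\pm\varepsilon_1,\dots,\pm\varepsilon_z$, where the $\varepsilon_j$ form a basis of $X^*(Z)$. Let $V_0$ and $V_{\pm j}$ be the weight spaces, of dimensions $2h+1$ and $m_j$. Since $g=h+\sum m_j$, we reach a contradiction by proving that $h=0$ and that all the $m_j$ are $1$.

The weights of $Z$ on $\bS$ are the $\sum(a_j-m_j/2)\varepsilon_j$ with $0\leq a_j\leq m_j$, with multiplicities $2^h\prod\binom{m_j}{a_j}$. Their convex hull is a box, which has $\mu=\frac12\sum m_j\varepsilon_j$ as a vertex. The stabilizer $\cN_\mu$ permutes $V_1,\dots,V_z$. Let $B$ and $B'$ be the images of $\cN_\mu$ and $\cN_\mu\cap\cG'$ in $SO(V_0)$. Both are finite.

\medskip
2) {\it Clifford theory.} Let $Y$ be a semisimple $\cG$-module and $\lambda$ a vertex of the convex hull of its weights. The weight space $Y_\lambda$ is the multiplicity space of the simple $\cG^0$-module with extremal weight $\lambda$. The stabilizer of the corresponding isotypic component is $\cG^0\cN_\lambda$. Hence the $\cN_\lambda$-submodules of $Y_\lambda$ correspond bijectively to the $\cG$-submodules of the $\cG$-span of $Y_\lambda$.

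\medskip
3) {\it Counting eigenvalues.} Let $a\in\cN\cap\cG'$ have order prime to $p$ modulo $Z$. Suppose that no cycle of $a$ on $\{\pm\varepsilon_j\}$ contains two opposite weights. We claim that $z(a|_{V_0})=0$, and that $a$ is scalar on each $V_j$ which it preserves.

Let $\lambda_1,\dots,\lambda_l$ be a cycle, so that $p\nmid l$, and let $s\in Z$. On the sum of these weight spaces, the eigenvalues of $as$ are all the $l$-th roots of the eigenvalues of $\prod\lambda_i(s)\cdot a^l$ on the first one. For general $s$, different cycles give disjoint sets of eigenvalues, and these avoid $\pm1$ and the eigenvalues on $V_0$. Thus $z(as)\geq z+z(a|_{V_0})$. The inequality is strict if the semisimple element $a$ preserves some $V_j$ without being scalar on it. This proves the claim.

In particular, when $p$ is odd, every non-trivial $p'$-element of $B'$ is an involution whose $(-1)$-eigenspace does not have dimension $2$. So $B'$ is a $\{2,p\}$-group with elementary abelian Sylow $2$-subgroups. It is solvable by Burnside's theorem.

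\medskip
4) {\it Case $(\alpha)$: $h=0$.} Suppose that $h\geq1$. By 2), $B$ is irreducible on $\bS_\mu$, which is projectively the spin module of $V_0$. Hence $O_p(B')=1$. So $C=O_2(B')$ is the Fitting subgroup of $B'$ and contains its own centralizer. It is therefore a Sylow $2$-subgroup. Thus $B'/C$ is a $p$-group, while $B/B'$ is cyclic.

Diagonalize $C$ in an orthogonal basis of $V_0$, and let $\tilde C$ be its preimage in $Spin(V_0)$. Write $|C|=2^\kappa$, and let $2^{n+1}$ be the order of the centre of $\tilde C$, so that $n\leq\kappa$. The irreducible representations of $\tilde C$ on which $-1$ acts by $-1$ have dimension $2^{(\kappa-n)/2}$. They are classified by their central characters, which form an affine space $\Omega$ of dimension $n$ over $\F_2$. Every element of $\tilde C$ other than $\pm1$ anticommutes with some product of two basis vectors, so its trace on $\bS_\mu$ is zero. Hence all the elements of $\Omega$ occur in $\bS_\mu$.

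So $B$ acts transitively on $\Omega$, by affine maps. The orbits of the normal $p$-group $B'/C$ have equal size, hence are points. Therefore a generator of $B/B'$ acts as a cycle of length $2^n$. A unipotent element of $GL_{n+1}(\F_2)$ has order less than $2(n+1)$, and so $n\leq2$.

The stabilizer of a point of $\Omega$ acts irreducibly, as a projective representation, on the corresponding multiplicity space. There $B'/C$ acts by scalars, and the quotient is cyclic. So the multiplicity is one, and counting dimensions gives $2h=\kappa+n$. Thus $C$ has index $2^n$ in the group of diagonal sign matrices of determinant $1$.

Let $r_i$ be the coordinate reflections. By 3), $C$ contains no $r_ir_j$ with $i\neq j$. So the $2h+1$ elements $r_1r_i$ are distinct modulo $C$, and $2h+1\leq2^n\leq4$. This forces $h=1$, $n=2$ and $\kappa=0$, which contradicts $n\leq\kappa$.

\medskip
5) {\it Case $(\alpha)$: $m_j=1$.} The vertices of the box now have multiplicity one. The simple $\cG^0$-summands of $\bS$ are conjugate under $\cN$, so all their extremal weights are vertices. Suppose that $m_j\geq2$. Then $\mu-\varepsilon_j$ is an interior point of an edge of the box. A summand having this weight must have both ends of the edge as weights. So it is the unique summand containing $\mu$, and $\mu-\varepsilon_j$ has multiplicity $m_j$ in it. But a weight on an edge of the weight polytope of a simple module has multiplicity one, since its weight space is obtained from an extremal vector by one divided power of a root vector. This is a contradiction.

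\medskip
6) {\it Zero weights.} Let $Y\subset\overline V$ be a non-trivial simple $\cG^0$-module in which the weight $0$ occurs. Its non-zero weights are among the $\pm\varepsilon_j$. They are therefore extremal, and form one Weyl orbit. One of them is a multiple of a root, because $0$ is a weight. It is then a root, being indivisible in $X^*(Z)$.

An orbit of roots which consists of a linearly independent set and its negative is the set of short roots of a factor of type $B_n$ ($n\geq1$), or the set of long roots of a factor of type $C_n$ ($n\geq2$). The second case is excluded, as $\frac12(\varepsilon_i+\varepsilon_j)\notin X^*(Z)$. So $Y$ is the natural simple module of type $B_n$. In characteristic $2$ that module has no zero weight. Hence $p$ is odd, $\dim Y=2n+1$ and $\dim Y_0=1$.

\medskip
7) {\it Case $(\beta)$.} Every element of $\cN$ of odd order modulo $Z$ satisfies the assumptions of 3). So $\cN$ acts on $V_0$ through a $2$-group, and the stabilizer of $\varepsilon_j$ acts projectively on $V_j$ through a $2$-group. By 2) the latter action is semisimple, hence scalar. As $\overline V$ has only finitely many submodules, 2) then gives $m_j=1$.

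By 6), the zero weight space of $\overline V$ is the space of $\cG^0$-invariants. On it $\cG$ acts semisimply through a $2$-group, hence trivially. But $\overline V$ has no stable line. So $h=0$.

\medskip
8) {\it Case $(\gamma)$.} The $\cG^0$-module $V$ has $f$ conjugate isotypic components, each of multiplicity $u$, and $fu$ divides $2g+1$. Each component meets $V_0$. By 6), the Weyl group of $\cG^0$ contains all the sign changes of the $\varepsilon_j$, so $\cG=\cG^0\cN_\mu$. (This is trivially true if $Z=1$.)

Hence $B=B'$ permutes transitively the zero weight spaces of the $f$ components. These have dimension $u$, and each is irreducible under its stabilizer. The degree of an irreducible modular representation of a solvable group divides the order of the group (Fong--Swan). So $f$ and $u$ both divide $|B|$. They are also prime to $2p$, hence $f=u=1$. Thus $V$ is the natural module of type $B_z$, and $z=g$. This is the final contradiction.
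\end{pf}

\subsection{Patching functors}

Fix a non-principal ultrafilter $\fU$ on the positive integers; ``almost all'' refers to $\fU$. In this subsection $Q$ denotes a finite set of sequences $\bq=(q_n)_{n\geq1}$. Here $q_n$ is an auxiliary prime of level $n$, whose parabolic does not depend on $n$. For each $n$, the primes $q_n$ ($\bq\in Q$) are required to be distinct, and $Q_n$ is the set they form.

Let $\cD(Q)$ be the category of sequences $D=(D_n)$ of free $k[\Delta_{Q_n}]$-modules, equipped with linear endomorphisms $U_{\bq,\xi}$ for $\bq\in Q$ and $\xi\in X_*(T)$. Endomorphisms attached to different $\bq$ must commute. Morphisms are sequences of linear maps commuting with the $U_{\bq,\xi}$. By Section 2,
$$C_Q=\big(C(U_1(Q_n))\big)_n$$
is a complex in $\cD(Q)$, on which $\prod_n\bT_{Q_n}$ acts.

A {\it patching functor} is a $k$-linear functor $F$ from $\cD(Q)$ to vector spaces over an algebraically closed field $E\supset k$, with two properties.

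\medskip
{\bf (F1)} $F$ preserves short exact sequences.

\medskip
{\bf (F2)} There is $c\geq1$ with the following property. Let $D$ be a complex in $\cD(Q)$ in degrees $[0,2d]$, let $a$ be an endomorphism of $D$, and let $i_0$ be an integer. If, for almost all $n$, $a_n$ kills $H^i(D_n)$ for all $i\geq i_0$, then $a^c$ kills $H^i(F(D))$ for all $i\geq i_0$.

\medskip\noindent
In particular, $F(D)$ is unchanged if finitely many $D_n$ are replaced by $0$. Call $F$ {\it exceptional} if $H^\bullet(F(C_Q))$ is finite-dimensional and its top non-zero degree is greater than $d$. A {\it point} of an exceptional $F$ is a system of eigenvalues $\theta:\prod_n\bT_{Q_n}\to E$ occurring in that top degree.

Let $\Gamma_\infty=\mathrm{Gal}(\overline\Q/\Q(\mu_{p^\infty}))$, and let $\Gamma^*\supset\Gamma^*_\infty$ be the ultrapowers of $\Gamma\supset\Gamma_\infty$. By (\ref{ann}) and (F2), a point $\theta$ factors through $\prod_\fU A_{Q_n}$. This is a local ring with residue field $k$. The determinants of Proposition 1 therefore define a semisimple representation
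$$\rho_\theta:\Gamma^*\to GL_{2g+1}(E).$$
It is self-dual with trivial determinant, and it specializes to $\bar\rho$ as in Lemma 2. The number $z(\rho_\theta(\sigma))$ is defined, since it depends only on eigenvalues.

\begin{pro}
Let $\theta$ be a point of an exceptional patching functor $F$, and let $\sigma\in\Gamma^*_\infty$ satisfy $z=z(\rho_\theta(\sigma))\geq1$. Then there are a set $Q'$, an exceptional patching functor $F'$ on $\cD(Q')$, and an element $\bq\in Q'$ whose Levi subgroup has $z$ linear blocks, such that the operators $y_1,\dots,y_z$ at $\bq$ act on $F'(C_{Q'})$ by multiplicatively independent scalars.
\end{pro}

\begin{pf}
Let $H=H^\bullet(F(C_Q))$. Let $b$ be its total dimension and $i>d$ its top degree. Fix $r>b$.

\medskip
1) {\it Choice of the primes.} Write $\sigma=(\sigma_n)$ with $\sigma_n\in\Gamma_\infty$. By the Chebotarev theorem, choose for each $n$ a list of $r$ primes $q_n\equiv1\bmod p^n$, prime to $N$ and outside $\Sigma\cup Q_n$, whose Frobenius has the same characteristic polynomial over $A_{Q_n}$ as $\sigma_n$. This gives a set $Q^+$ of $r$ sequences. Put $Q'=Q\cup Q^+$.

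The ring $R$ of Section 2.3, formed for $Q^+$, acts on the $\theta$-eigenspace of $H^i$. Choose a system of eigenvalues $t=(t_\bq)$ for it. Each $t_\bq$ lies in the maximal torus of $GSpin_{2g+1}(E)$, and its image in $SO_{2g+1}$ has the eigenvalues of $\rho_\theta(\sigma)$. So the roots which are trivial on $t_\bq$ span a space of dimension $g-z$. After conjugating $t_\bq$, the roots in this space are those of a standard Levi subgroup. We attach to $\bq$ the dual standard parabolic of $G$; its Levi subgroup has $z$ linear blocks. The derived group of $GSpin_{2g+1}$ is simply connected. Hence $W_t$ is generated by the reflections in roots trivial on $t$, and so $W_t\subset W_M$.

Let $x$ denote the list of the $rz$ elements $y_{\bq,j}-1$, for $\bq\in Q^+$. The complex $C_{Q'}/(x)$ has parahoric level at $Q^+$. Lemma 1 gives $e\in R_M\otimes E$ such that
\begin{equation}\label{fib}
H^\bullet\big(F(C_{Q'}/(x))\big)[1/e]\cong H_t .
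\end{equation}
This space has dimension at most $b$, and its top degree is $i$. Write $e$ as an $E$-linear combination of products, over $\bq\in Q^+$, of operators $[K_P\xi K_P]$. We also write $e$ for the same combination of products of the $U_{\bq,\xi}$.

\medskip
2) {\it The support of the top cohomology.} Put $\Lambda_m=E[[x]]/(x)^m$. For $D\in\cD(Q')$, let
$$F_m(D)=F(D/(x)^m)[1/e].$$
When $p^n\geq m$, the module $D_n/(x)^m$ is free over $k[\Delta_{Q_n}]\otimes k[x]/(x)^m$. By (F1), the functor $Y\mapsto F(D/(x)^m\otimes Y)$ is exact on finite $k[x]/(x)^m$-modules. It is therefore given by the tensor product with $F(D/(x)^m)$. So $F_m(D)$ is flat, hence free, over $\Lambda_m$, and $F_{m+1}(D)\otimes\Lambda_m=F_m(D)$.

The complex $F_m(C_{Q'})$ is homotopy equivalent to a minimal complex of free $\Lambda_m$-modules, unique up to isomorphism. By (\ref{fib}), its ranks are the dimensions of the graded pieces of $H_t$. Passing to the limit, we get a minimal complex $\cP$ of finite free $E[[x]]$-modules such that $\cP\otimes\Lambda_m$ is homotopy equivalent to $F_m(C_{Q'})$ for every $m$.

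The module $H^i(\cP)=\mathrm{coker}(\cP^{i-1}\to\cP^i)$ is non-zero, and it has a presentation with at most $b$ relations. Let $\p$ be a minimal prime of its support. The bound for the height of an ideal of maximal minors \cite{EN} gives $\mathrm{ht}\,\p\leq b$.

Suppose that for every $\bq\in Q^+$ the $y_{\bq,j}$ were multiplicatively dependent modulo $\p$. Then $\p$ would contain $r$ non-zero power series in pairwise disjoint sets of variables. These form a regular sequence, which contradicts $r>b$. So for some $\bq$ the $y_{\bq,j}$ are independent modulo $\p$.

\medskip
3) {\it The new functor.} The Noetherian local domain $E[[x]]/\p$ is not a field. So it is dominated by a discrete valuation ring $\fo$ of its fraction field; let $u$ be a uniformizer. Put $\fo^*=\prod_\fU\fo/u^m$, the ultraproduct being taken over $m$. The quotient $\fo^*/\bigcap_ju^j\fo^*$ is a domain containing $\fo$. Let $E'$ be an algebraic closure of its fraction field, and define
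$$F'(D)=\Big(\prod_\fU F_m(D)\otimes_{\Lambda_m}\fo/u^m\Big)\otimes_{\fo^*}E'.$$

In $\fo^*$, finitely generated ideals and annihilators of elements are principal, and they are computed termwise. So an ultraproduct of free $\fo/u^m$-modules is flat over $\fo^*$. Thus each of the three tensor products in the construction, the first being $D\mapsto D/(x)^m$, is applied to flat modules. This gives (F1) for $F'$.

For (F2), take a complex of flat modules in degrees $[0,2d]$, and an endomorphism $a$ which kills its cohomology in degrees $\geq i_0$. By the Tor spectral sequence, $a^{2d+1}$ kills the cohomology in degrees $\geq i_0$ of its tensor product with any module. Inverting $e$ and taking ultraproducts are exact operations. So $F'$ satisfies (F2) with the constant $(2d+1)^3c$.

Finally, $F'(C_{Q'})$ is homotopy equivalent to $\cP\otimes_{E[[x]]}E'$, and the map $E[[x]]\to E'$ has kernel $\p$. Its cohomology is therefore finite-dimensional, and non-zero in degree $i$. The $y_{\bq,j}$ act through their images in $E'$.
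\end{pf}

\subsection{Deducing the theorems}

The first half of $(*)$ is Proposition 2. Suppose that the second half fails. Then $F(D)=(\prod_\fU D_n)\otimes_k\bar k$ is an exceptional patching functor on $\cD(\emptyset)$, and at its point $\rho_\theta=\bar\rho$. Let $z$ be the largest value of $z(\rho_\theta(\sigma))$, taken over all exceptional patching functors, all their points $\theta$, and all $\sigma\in\Gamma^*_\infty$.

\medskip\noindent
{\bf Claim:} $z=g$.

\medskip
The group $\mathrm{Gal}(\Q(\mu_{p^\infty})/\Q(\mu_p))$ is pro-$p$. In case (c), a suitable $p$-power of the given element therefore lies in $\bar\rho(\Gamma_\infty)$. It is still regular, so $z=g$.

In the other cases, Lemma 2 lets us view each $\rho_\theta$ as a homomorphism into $SO(V)$. Let $\cG$ and $\cG'$ be the Zariski closures of the images of $\Gamma^*$ and $\Gamma^*_\infty$. The group $\Gamma^*/\Gamma^*_\infty$ is the ultrapower of $\Z_p^\times$. It is commutative and has the same finite quotients as $\Z_p^\times$. In case (b) with $p$ odd, Clifford theory shows that $\bar\rho$ stays irreducible on $\Gamma_\infty$, since $p\nmid2g+1$. So, by Lemma 2, the pair $(\cG,\cG')$ satisfies $(\alpha)$, $(\beta)$ or $(\gamma)$. Lemma 3 with $Z=1$, applied to $\bar\rho$, gives $z\geq1$.

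Suppose that $z<g$. Take $F'$ and $\bq$ from Proposition 4, and let $\theta'$ be a point of $F'$. The element $\tau=(\tau_{q_n})$ lies in $\Gamma^*_\infty$. By Proposition 1(ii), the eigenvalues of $\rho_{\theta'}(\tau)$ are $1$ and the $y_j^{\pm1}$, and $y_1,\dots,y_z$ are multiplicatively independent. So its semisimple part generates a dense subgroup of the connected centre of a Levi subgroup, of dimension $z$. This torus lies in $\cG'$. By Lemma 3, the open subset $\{s:z(s)>z\}$ of $\cG'$ is non-empty. It therefore meets $\rho_{\theta'}(\Gamma^*_\infty)$, which contradicts the maximality of $z$. The claim is proved.

\medskip
Apply Proposition 4 once more, now with $z=g$. The parabolic at $\bq$ is the Borel subgroup, and $\delta=(\delta_{q_n})$ acts on $F'(C_{Q'})$ by a non-zero scalar. By Proposition 3 and (F2), a power of $\delta$ kills $H^i(F'(C_{Q'}))$ for all $i>d$. This is impossible, since $F'$ is exceptional. So $(*)$ holds, and Theorems 1 and 2 are proved.\hfill$\square$

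\subsection{Examples}

1) Let $p=3$ and $g\geq2$. Take $2g$ independent quadratic characters, one of which is the cyclotomic character modulo $3$. Let $\bar\rho$ be the sum of these characters and of their product. The preimage of its image in the spin group spans the even Clifford algebra, so (Irr) holds. If $q\equiv1\bmod3$, some root is trivial on $\bar\rho(\mathrm{Frob}_q)$. If $q\equiv-1\bmod3$, then $\bar\rho(\mathrm{Frob}_q)\neq1$, and some root takes the value $-1$ on it. So $\bar\rho$ is generic at no unramified prime.

\medskip\noindent
2) Let $g=2$ and $p=5$, so that $p>2g$. Let $\bar\rho$ have image the group $\{\pm1\}^4\rtimes(\F_5\rtimes\F_5^\times)$ of signed permutations in $SO_5$, the quotient $\F_5^\times$ being given by the cyclotomic character. Again (Irr) holds. Let $t$ be the semisimple part of $\bar\rho(\mathrm{Frob}_q)$, and let $\zeta$ be a primitive eighth root of unity. If $q\equiv1$, then $t^2=1$. If $q\equiv-1$, then $t$ has the eigenvalue $-1$ or is conjugate to $(\zeta^2,\zeta^2)$. If $q\equiv\pm2$, then $t$ is conjugate to $(\zeta^2,-1)$ or $(\zeta,\zeta^3)$. In each case some root takes the value $q$.

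\medskip\noindent
3) Let $p=g=3$. Let $\bar\rho$ be the sum of the seven non-trivial characters of a triquadratic field containing $\sqrt{-3}$. It satisfies (NE) and is nowhere generic, and $z(s)=0$ for every $s$ in its image. Our induction cannot start, and we do not know whether Theorem 1 holds for it.

\section{Application to Taylor--Wiles systems}

\begin{cor}
Assume the hypotheses of Theorem 1 or of Theorem 2. Let $U'\supset U(N)$ be a normal subgroup of $U$, and let $L$ be an $\cO$-free coefficient module for $U$. Then $H^d(S_{U'},L)_\m$ is a projective $\cO[U/U']$-module. It is free if $U/U'$ is a $p$-group.
\end{cor}

\begin{pf}
This module is $\cO$-free, and its reduction is $H^d(S_{U'},L/\varpi)_\m$. The reduction is the only cohomology group of a bounded complex of projective modules over the self-injective algebra $k[U/U']$. So it is projective, and hence so is the module itself.
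\end{pf}

Enlarging $N$ so that it contains a given set of Taylor--Wiles primes, we obtain the freeness theorem of \cite[\S10]{MT} under (Irr) alone.

\end{document}
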